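\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hl}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ip}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Blow-up for the periodic mBO equation]{Finite time blow-up and the sharp threshold for the periodic modified Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
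We show that the focusing modified Benjamin-Ono equation on the torus has smooth solutions that blow up in finite time. Their mass is that of the ground state $Q$ of the line, which is the sharp threshold for global existence in the energy space. At this mass, blow-up occurs at every energy above $(\int Q)^2/4\pi$ and at no energy below it. The proof rests on a profile, accurate to all orders, for a soliton that runs through its own wake infinitely many times.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction, main results and notations}

This paper concerns the formation of singularities for the focusing modified Benjamin-Ono (mBO) equation
\begin{equation}\label{mBO}
\begin{cases}
\partial_t u+\Hl\partial_x^2u=\partial_x(u^3),\\
u(0,x)=u_0(x).
\end{cases}
\end{equation}
Here $u$ is real-valued, $x\in\T=\R/2\pi\Z$, and the Hilbert transform $\Hl$ is normalized so that $D=\Hl\partial_x$ has symbol $|k|$. The function $\sqrt3\,u$ solves the equation with the nonlinearity $u^2u_x$ used in \cite{GLM}. Equation \eqref{mBO} is the cubic version of the internal wave model of Benjamin \cite{Ben} and Ono \cite{Ono}, and it is $L^2$-critical. Its flow conserves the integral, the mass and the energy
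\[
\int_\T u\,dx,\qquad M(u)=\int_\T u^2dx,\qquad E(u)=\int_\T\Bigl(\frac12uDu-\frac14u^4\Bigr)dx .
\]

Local well-posedness in $H^s$, $s>3/2$, follows from the energy method \cite{Io}. On the line, Kenig and Takaoka \cite{KT} reached the energy space $H^{1/2}$. On the torus, Molinet and Ribaud \cite{MR} treated $H^1$, and Guo, Lin and Molinet \cite{GLM} treated $H^{1/2}$. Schippa \cite{Sch} then obtained a priori bounds for $s>1/4$, and Kishimoto \cite{Ki} proved unconditional uniqueness for $s>1/2$. The result of \cite{GLM} gives global solutions in the defocusing case. In the focusing case its authors state the expectation that blow-up occurs.

The blow-up theory for critical equations of this type has been developed on the line. For the quintic generalized KdV equation we mention Merle \cite{Me01}, Martel and Merle \cite{MM}, the minimal mass solution of Martel, Merle and Rapha\"el \cite{MMR}, and the finite point blow-up of Martel and Pilod \cite{MP2}. Kenig, Martel and Robbiano \cite{KMR} treated dispersions close to that of KdV. The work closest to ours is that of Martel and Pilod \cite{MP}, who constructed a minimal mass blow-up solution of mBO in $H^{1/2}(\R)$. We know of no published example of blow-up for \eqref{mBO} on $\T$.

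Our aim is to confirm the expectation of \cite{GLM} and to find where blow-up begins. Let $Q$ be the ground state of the line, that is, the even positive solution of $DQ+Q=Q^3$ on $\R$ that optimizes the Gagliardo-Nirenberg inequality \cite{FL}. Set
\[
M_Q=\int_\R Q^2,\qquad I=\int_\R Q,\qquad E_*=\frac{I^2}{4\pi},\qquad q_\la(x)=\sum_{n\in\Z}Q\Bigl(\frac{x+2\pi n}{\la}\Bigr).
\]

\begin{theorem}\label{thm1}
Let $E_0>E_*$, and let $\mu>0$ be defined by
\begin{equation}\label{law}
E_0=E_*\,\pi\mu\coth(\pi\mu).
\end{equation}
There exist $T>0$ and a solution $u\in C^\infty([0,T)\times\T)$ of \eqref{mBO} with $\int_\T u=0$, $M(u)=M_Q$ and $E(u)=E_0$, such that
\[
\lim_{t\uparrow T}\,(T-t)\|D^{1/2}u(t)\|_{L^2}^2=\frac{M_Q}{2\mu}.
\]
More precisely, as $t\uparrow T$,
\[
u(t)-\la(t)^{-1/2}q_{\la(t)}(\cdot-x(t))\to0\quad\text{in }H^{1/2}(\T)\cap L^\infty(\T),
\]
where $\la$ and $x$ are smooth real functions with
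\[
\la(t)=2\mu(T-t)+O\bigl((T-t)^{3/2}\bigr),\qquad x(t)=\frac1{2\mu}\log(T-t)+O(1).
\]
\end{theorem}

The next theorem shows that the mass, the mean, the constant $E_*$ and the exponent of the rate are all optimal.

\begin{theorem}\label{thm2}
Let $u_0\in H^{1/2}(\T)$ with $M(u_0)\le M_Q$, and let $u$ be the maximal solution of \eqref{mBO}.

\textup{(a)} If $M(u_0)<M_Q$, or $\int_\T u_0\neq0$, or $E(u_0)<E_*$, then $u$ is global and bounded in $H^{1/2}$.

\textup{(b)} If $u$ blows up at a finite time $T>0$, then $\|D^{1/2}u(t)\|_{L^2}^2\gtrsim(T-t)^{-1}$ near $T$. Moreover $u$ concentrates as a single bubble, whose center goes around $\T$ infinitely many times.
\end{theorem}

Among all values of $(\int u,M,E)$ with $M\le M_Q$, the only one for which these results do not decide whether blow-up is possible is $(0,M_Q,E_*)$. We do not address uniqueness of the solutions of Theorem \ref{thm1}. Note that for each integer $k\ge1$, the function $k^{1/2}u(k^2t,kx)$ is a blow-up solution with $k$ bubbles.

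It is useful to compare with the critical nonlinear Schr\"odinger equation. There the bubble collapses at a fixed point, so blow-up on a compact domain can be obtained by localizing a Euclidean solution, see \cite{OT,BGT}. (For explicit periodic examples in an integrable model, see \cite{CL}.) Theorem \ref{thm2}(b) rules this out for minimal mass solutions of \eqref{mBO}. A soliton of width $\la$ has integral $I\la^{1/2}$, so it must leave a wake behind as it shrinks. On the line it never meets this wake again. On the torus it crosses the wake on every turn, and the interaction enters at leading order. This produces the law \eqref{law} and the gap $E_*$. There is no gap on the line, where dilations of the solution of \cite{MP} give all positive energies. An energy gap of a different origin appears for the inhomogeneous Schr\"odinger equation in \cite{RS}.

Let us describe the proof of Theorem \ref{thm1}. As in \cite{Me90,RS,MMR,MP}, the solution is a limit of solutions whose data are prescribed closer and closer to the singular time. The arguments of \cite{MMR,MP} use one-sided localized functionals, which exploit that radiation leaves the soliton for good. These are not available on $\T$, and we replace them by two ingredients.

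The first is a profile whose error is $O(\la^N)$ for every $N$. Expansions of high order exist for generalized KdV on the line \cite{CM}, but the slow decay of $Q$ is identified in \cite{MP} as an obstacle for mBO. We avoid explicit expansions and iterate in classes of symbols with values in $L^1(\T)$. Each step reduces to a scalar delay equation, in which the delay is one turn.

The second is a proof that perturbations of this profile grow at most like a fixed power of $\la$. The conservation laws bound the perturbation by a single linear functional, and this functional satisfies a closed differential inequality. No virial or monotonicity formula is needed. The principle of beating a polynomial loss by a very accurate ansatz is classical \cite{BW,KST}, and controlling the remainder by conservation laws and a scalar quantity is in the spirit of \cite{JL}.

\subsection{Notations}
We write $A\les B$ if $A\le CB$ with $C$ independent of $\la$ and $t$. The scale $\la$ ranges over $(0,\la_0]$, where the small number $\la_0$ is fixed in Lemma \ref{lem:coer}. For real functions on $\T$ we set
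\[
\ip{f,g}=\frac1\la\int_\T fg\,dx,\qquad |f|_\la^2=\ip{f,f},\qquad \|f\|_\la^2=\ip{(1+\la D)f,f}.
\]
These are the $L^2$ product and the $L^2$ and $H^{1/2}$ norms in the variable $y=x/\la$. In particular $\ip{|f|^p,1}\les\|f\|_\la^p$ for $2\le p<\infty$. We also set
\[
\theta=\la\partial_\la,\qquad\Theta=\theta-\tfrac12,\qquad\Lambda=\tfrac12+y\partial_y .
\]

A \emph{family} is a smooth real function $f(\la,x)$ on $(0,\la_0]\times\T$. We say that $f\in\B^\gamma$ if
\[
\|\theta^k(\la\partial_x)^jf(\la)\|_{L^1(\T)}\le C_{jk}\la^\gamma\quad\text{for all }j,k\ge0 .
\]
We say that $f\in\A^\gamma$ if $f$ and $\partial_xf$ are in $\B^\gamma$, and that $f\in S^\gamma$ if $f\in\B^\gamma$ does not depend on $x$. The index $\infty$ denotes the intersection over all $\gamma$. Since $W^{1,1}(\T)\subset L^\infty(\T)$, the following rules hold, and we use them without comment:
\begin{gather*}
\B^{\gamma+1}\subset\A^\gamma\subset\B^\gamma,\qquad \A^\gamma\A^{\gamma'}\subset\A^{\gamma+\gamma'},\qquad \A^\gamma\B^{\gamma'}\subset\B^{\gamma+\gamma'},\qquad \ip{\A^\gamma,\B^{\gamma'}}\subset S^{\gamma+\gamma'-1},\\
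\|f\|_{L^\infty}+\la^{1/2}|f|_\la\les\la^{\gamma}\ \text{ if }f\in\A^\gamma,\qquad \|f\|_{L^\infty}+|f|_\la\les\la^{\gamma-1}\ \text{ if }f\in\B^\gamma .
\end{gather*}

Finally, $\Y$ is the space of smooth $g$ on $\R$ with $|g^{(k)}(y)|\le C_k(1+|y|)^{-2-k}$ for all $k$. It is stable under $\partial_y$, $y\partial_y$ and products, and under $D$ \cite[Section 2.1]{MP}. It is stable under convolution because $(y(f*g))'=(yf)'*g+f*(yg)'$. For $g\in\Y$ and $f$ on $\T$ we define
\[
[g](\la,x)=\sum_{n\in\Z}g\Bigl(\frac{x+2\pi n}\la\Bigr),\qquad g\star f(x)=\int_\R g(y)f(x-\la y)\,dy .
\]

\section{The profile equation}

In this section we pass to the frame of the soliton and collect the identities used later. Let $L=D+1-3Q^2$. We need the following facts from \cite{FL} and \cite[Section 2.1]{MP}.
\begin{itemize}
\item[(Q1)] $Q\in\Y$, and $\int|D^{1/2}Q|^2=\frac12\int Q^4=M_Q$.
\item[(Q2)] $\int g^4\le\frac2{M_Q}\int g^2\int|D^{1/2}g|^2$ for $g\in H^{1/2}(\R)$. Equality holds only for multiples of dilates and translates of $Q$.
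\item[(Q3)] $\ker L=\R Q'$, $L\Lambda Q=-Q$ and $\int Q\Lambda Q=0$. Moreover $\int gLg>0$ for every nonzero $g\in H^{1/2}(\R)$ orthogonal in $L^2$ to $Q$, $Q'$ and $\Lambda Q$.
\end{itemize}

For a family $W$ and a scalar function $\beta(\la)$, set
\begin{gather*}
\rho(W)=\la DW+W-W^3,\qquad \Psi(W,\beta)=\beta\,\Theta W+\partial_x\rho(W),\\
e(W)=\tfrac12\ip{\la DW,W}-\tfrac14\ip{W^4,1},\qquad \cL_W=\la D+1-3W^2 .
\end{gather*}
Then $M(\la^{-1/2}W)=|W|_\la^2$ and $E(\la^{-1/2}W)=\la^{-1}e(W)$. If $\dot\ell=\beta(\ell)$ and $\dot X=1/\ell$, the function
\begin{equation}\label{defU}
U(t,x)=\ell(t)^{-1/2}\,W\bigl(\ell(t),x+X(t)\bigr)
\end{equation}
satisfies
\begin{equation}\label{eqU}
\partial_tU+\Hl\partial_x^2U-\partial_x(U^3)=\ell^{-3/2}\Psi(W,\beta)(\ell,x+X).
\end{equation}
So we want to solve $\Psi(W,\beta)=0$. Write $\rho=\rho(W)$ and $\Psi=\Psi(W,\beta)$. Since $\ip{\rho_x,\rho}=\ip{\rho_x,W}=0$, the three conservation laws take the form
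\begin{equation}\label{cons}
\int_\T\Psi=\beta\,\Theta\!\int_\T W,\qquad\ip{\Psi,W}=\frac\beta2\,\theta|W|_\la^2,\qquad\ip{\Psi,\rho-W}=\beta(\theta-1)e(W).
\end{equation}
From $\theta\rho=\cL_W\theta W+\la DW$ and $\cL_WW=\rho-2W^3$ we also get
\begin{equation}\label{scal}
\cL_W\Theta W=\Theta\rho-\rho+W .
\end{equation}

The first approximation is $q=[Q]$, and we write $\cL=\cL_q$. For $g\in\Y$ we have $\theta[g]=-[yg']$, $\la\partial_x[g]=[g']$ and $\la D[g]=[Dg]$. Hence $[g]\in\B^1$. For $f,g\in\Y$,
\[
\|[f][g]-[fg]\|_{L^1}\le\la\sum_{n\ne0}\int_\R|f(y)g(y+2\pi n/\la)|\,dy\les\la^3 .
\]
Applying $\theta$ or $\la\partial_x$ gives expressions of the same form, so $[f][g]-[fg]\in\B^3$. With (Q1) this gives
\begin{equation}\label{per}
\ip{[f],[g]}-\int_\R fg\in S^2,\qquad\cL[g]-[Lg]\in\B^3,\qquad\rho(q)\in\B^3,\qquad e(q)\in S^2 .
\end{equation}
Put $\phi=-\frac2I\Lambda Q$. This function is even, $\int\phi=1$, and $\Theta q=\frac I2[\phi]$.

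The following formal computation explains \eqref{law}; it is not used in the proofs. Take $\beta=2\mu$ and $W\approx q+\la w_0(x)$. Then $\rho\approx\la w_0$ and $[\phi]\approx\la\delta_0$, so $\Psi=0$ becomes $w_0'+\mu w_0=-\mu I\delta_0$ on $\T$. Thus
\[
w_0(x)=-\frac{\mu I\,e^{-\mu x}}{1-e^{-2\pi\mu}},\qquad0<x<2\pi .
\]
This is the wake, and it is present on both sides of the soliton. The energy turns out to be $-\frac I4(w_0(0^+)+w_0(0^-))=\frac{I^2}4\mu\coth\pi\mu$.

We will compare a solution $u$ of \eqref{mBO} with a profile by writing
\begin{gather}
u(t,x-\xi(t))=\la(t)^{-1/2}\bigl(W(\la(t),x)+\ep(t,x)\bigr),\label{dec}\\
\ip{\ep,[\Lambda Q]}=\ip{\ep,[Q']}=0 .\label{orth}
\end{gather}
Set $m_1=\la(\dot\la-\beta(\la))$, $m_2=\la\dot\xi-1$ and $\cN=3W\ep^2+\ep^3$. Then \eqref{mBO} reads
\[
\la\ep_t-\tfrac12\dot\la\ep=-\Psi-\la^{-1}m_1\Theta W-m_2(W+\ep)_x-(\cL_W\ep-\cN)_x .
\]
Testing against a family $F$, evaluated at $\la(t)$, gives
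\begin{equation}\label{test}
\begin{split}
\la^2\frac d{dt}\ip{\ep,F}={}&-\la\ip{\Psi,F}-m_1\ip{\Theta W,F}+m_2\ip{W+\ep,\la F_x}\\
&+\ip{\ep,\cL_W\la F_x}-\ip{\cN,\la F_x}+(\la\beta+m_1)\ip{\ep,\Theta F}.
\end{split}
\end{equation}
Suppose that $W\in q+\A^1$, that $\beta$ is bounded, and that $\la$ and $\|\ep\|_\la$ are small. For $F=[\Lambda Q]$ and $F=[Q']$, the matrix of the coefficients of $(m_1,m_2)$ in \eqref{test} is close to $\mathrm{diag}(\int(\Lambda Q)^2,-\int Q'^2)$. It is also the Jacobian of the conditions \eqref{orth} with respect to $(\la\partial_\la,\la\partial_\xi)$. By the implicit function theorem, \eqref{orth} therefore determines locally unique parameters, which are $C^1$ in time. Moreover
\begin{equation}\label{mod}
|m_1|+|m_2|\les\|\ep\|_\la+\|\Psi\|_{L^1}.
\end{equation}
Only smooth test functions are involved, so all this holds for $u\in C_tH^{1/2}$.

\section{The main estimates and proof of the theorems}

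We first prove three linear lemmas. We then state the two main propositions and deduce the theorems. Throughout we use the local theory \cite[Theorem 1.1]{GLM}: for $s\ge1/2$, problem \eqref{mBO} is locally well-posed in $H^s(\T)$, on a time interval that depends only on $\|u_0\|_{H^{1/2}}$. In particular the conservation laws hold in $H^{1/2}$, and a solution persists with its regularity as long as its $H^{1/2}$ norm stays bounded.

\subsection{Linear estimates}
We will use the formula
\begin{equation}\label{gag}
\int_\T fDf=\frac1{2\pi}\int_{-\pi}^\pi\int_\R\frac{|f(x)-f(x')|^2}{|x-x'|^2}\,dx'dx
\end{equation}
and its analogue on the line.

\begin{lemma}\label{lem:lim}
Let $\la_n\to0$ and let $\|h_n\|_{\la_n}$ be bounded. Along a subsequence, $h_n(\la_n\cdot)$ converges in $L^2_{loc}(\R)$ and almost everywhere to some $h\in H^{1/2}(\R)$, with
\[
\int h^2\le\liminf|h_n|^2_{\la_n},\qquad\int h^2+|D^{1/2}h|^2\le\liminf\|h_n\|_{\la_n}^2 .
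\]
Moreover $\ip{q^2h_n,h_n}\to\int Q^2h^2$, and $\ip{h_n,[g]}\to\int hg$ for all $g\in\Y$.
\end{lemma}

\begin{proof}
Rescale \eqref{gag} and apply Rellich's theorem and Fatou's lemma. For the last two limits, use that $[g](\la,\la y)=g(y)+O(\la^2)$ for $|y|\le\pi/\la$.
\end{proof}

\begin{lemma}\label{lem:coer}
There are $c,C,\la_0>0$ such that for $\la\le\la_0$,
\begin{equation}\label{coer}
\ip{\cL h,h}\ge c\|h\|_\la^2-C\sum_{g\in\{Q,Q',\Lambda Q\}}\ip{h,[g]}^2 ,
\end{equation}
and the operator $\tL h=\cL h+\ip{h,[Q']}[Q']$ is invertible, with
\begin{equation}\label{inv}
|h|_\la+|\la Dh|_\la\le C|\tL h|_\la .
\end{equation}
\end{lemma}

\begin{proof}
If \eqref{coer} fails, there are $\la_n\to0$ and $h_n$ with $\|h_n\|_{\la_n}=1$ and $\ip{\cL h_n,h_n}+n\sum_g\ip{h_n,[g]}^2\le1/n$. The limit $h$ is orthogonal to $Q,Q',\Lambda Q$ and satisfies $\int hLh\le1-3\int Q^2h^2\le0$. In particular $h\ne0$, which contradicts (Q3).

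Next suppose that $\la_n\to0$, $\|h_n\|_{\la_n}=1$ and $|\tL h_n|_{\la_n}\to0$. Testing against $[g]$ and using \eqref{per}, we get $\int hLg+\int hQ'\int gQ'=0$ for all $g\in\Y$. The choice $g=Q'$ gives $\int hQ'=0$. Hence $Lh=0$, and so $h=0$. Then $1=\ip{\tL h_n,h_n}+o(1)\to0$, which is absurd. Thus $\|h\|_\la\les|\tL h|_\la$ for small $\la$, and the equation gives the bound on $\la Dh$. As $\tL$ is self-adjoint, it is invertible.
\end{proof}

Let $\|f\|_{BV}$ be the sum of the supremum norm and the total variation of $f$ on $\T$. Interpolation between $L^1$ and $L^\infty$ gives
\begin{equation}\label{shift}
\|f(\cdot+z)-f\|_{L^2}\les|z|^{1/2}\|f\|_{BV},\qquad z\in\R .
\end{equation}

\begin{lemma}\label{lem:star}
Let $g\in\Y$, and let $f\in BV(\T)$ depend smoothly on $\la$.

\textup{(a)} $\theta(g\star f)=g\star\theta f-(yg)'\star f$ and $\la\partial_x(g\star f)=g'\star f$. Also $g\star\delta_0=\la^{-1}[g]$ and $\ip{\phi\star f,[\phi]}=((\phi*\phi)\star f)(0)$.

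\textup{(b)} $\|g\star f\|_{W^{1,1}}\les\|f\|_{BV}$. If $\int g=0$, then $|g\star f|_\la\les\|f\|_{BV}$.

\textup{(c)} If $g$ is even, then
\[
\Bigl|g\star f(0)-\frac{f(0^+)+f(0^-)}2\int g\Bigr|\les\la^{1/2}\|f\|_{W^{1,\infty}(0,2\pi)} .
\]
\end{lemma}

\begin{proof}
The operator $g\star$ is convolution with $\la^{-1}g(\cdot/\la)$. This gives (a) and the first bound in (b). The other two bounds use $\int|y|^{1/2}|g|<\infty$. For (b) combine it with \eqref{shift}. For (c) combine it with $|f(z)-f(0^\pm)|\les|z|^{1/2}\|f\|_{W^{1,\infty}(0,2\pi)}$, valid for $\pm z>0$.
\end{proof}

\subsection{Main nonlinear estimates}
Fix $E_0$ and $\mu$ as in \eqref{law}. Constants may depend on them.

\begin{proposition}[Estimates of the profile]\label{prop:W}
There exist $W\in q+\A^1$ and $\beta\in2\mu+S^{1/2}$ such that
\[
\Psi(W,\beta)\in\B^\infty,\qquad e(W)-\la E_0\in S^\infty .
\]
Moreover $\la D(W-q)\in\B^{3/2}$, and $\rho=\rho(W)$ satisfies
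\begin{equation}\label{rho}
\rho\in\A^1,\qquad|\Theta\rho-\tfrac12\rho|_\la\les\la .
\end{equation}
\end{proposition}

As $\la\to0$ we have $\la^{-1/2}\int_\T W\to0$ and $|W|_\la^2\to M_Q$. Integrating \eqref{cons} from $\la=0$ thus gives
\begin{equation}\label{massW}
\int_\T W=O(\la^N),\qquad|W|_\la^2=M_Q+O(\la^N)\qquad\text{for all }N .
\end{equation}
For small $t>0$ define $\ell(t)$ by $\int_0^{\ell(t)}d\la/\beta(\la)=t$, and let $X$ be a primitive of $1/\ell$. Then
\begin{equation}\label{ellX}
\ell(t)=2\mu t+O(t^{3/2}),\qquad X(t)=\frac1{2\mu}\log t+O(1).
\end{equation}
Let $U$ be given by \eqref{defU}. It blows up as $t\downarrow0$.

\begin{proposition}[Estimates of the remainder]\label{prop:u}
For each integer $k\ge3$ there is $T_k>0$ with the following property. For $0<t_0<T_k$, the solution of \eqref{mBO} with $u(t_0)=U(t_0)$ exists on $[t_0,T_k]$, and for every $N$,
\[
\|u(t)-U(t)\|_{H^k}\le C_{k,N}\,t^N,\qquad t_0\le t\le T_k .
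\]
The constants do not depend on $t_0$.
\end{proposition}

Proposition \ref{prop:W} is proved in Section \ref{sec:W}. We assume it until then.

\subsection{Proof of Proposition \ref{prop:u}}
We write $O(t^\infty)$ for a quantity bounded by $C_Nt^N$ for every $N$, uniformly in $t_0$. Decompose $u$ as in \eqref{dec}--\eqref{orth}, starting from $(\la,\xi,\ep)=(\ell(t_0),X(t_0),0)$. Let $T_0$ be small. By the local theory and the discussion before \eqref{mod}, the solution and its decomposition can be continued as long as $t\le T_0$ and
\begin{equation}\label{boot}
\mu t\le\la(t)\le3\mu t,\qquad\|\ep(t)\|_\la\le\la(t).
\end{equation}
We work on the maximal interval where this holds.

{\bf Step 1.} We bound $\ep$ by the scalar quantity $J=\ip{\ep,\rho}$.

Since $t_0\le t$, we have $M(u)=M_Q+O(t^\infty)$ and $E(u)=E_0+O(t^\infty)$. The same is true of $\la^{-1/2}W(\la)$ at $\la=\la(t)$. Comparing the values of $M$ and of $\la E+\frac12M$, we get
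\begin{gather}
2\ip{\ep,W}+|\ep|_\la^2=O(t^\infty),\label{mep}\\
J+\tfrac12\ip{\cL_W\ep,\ep}=O(\|\ep\|_\la^3)+O(t^\infty).\notag
\end{gather}
Now $\|W-q\|_{L^\infty}\les\la$ and $|W-q|_\la\les\la^{1/2}$. Hence $\cL_W-\cL=O(\la)$, and \eqref{mep} gives $|\ip{\ep,q}|\les\la^{1/2}\|\ep\|_\la+O(t^\infty)$. By \eqref{coer} and \eqref{orth},
\begin{equation}\label{epJ}
\|\ep\|_\la^2\les|J|+O(t^\infty).
\end{equation}

{\bf Step 2.} We estimate $J$.

Take $F=\rho$ in \eqref{test}. We have $\ip{W,\rho_x}=0$, and $\beta\ip{\Theta W,\rho}=\ip{\Psi,\rho}=O(t^\infty)$. From $\rho_x=\Psi-\beta\Theta W$ and \eqref{scal},
\[
\cL_W\rho_x+\beta\Theta\rho=\beta(\rho-W)+\cL_W\Psi .
\]
Therefore
\[
\la^2\dot J=\la\beta\bigl(J-\ip{\ep,W}\bigr)+\tfrac12m_1J+m_1\ip{\ep,\Theta\rho-\tfrac12\rho}+\ip{m_2\ep-\cN,\la\rho_x}+O(t^\infty).
\]
By \eqref{rho} we have $\la\rho_x\in\B^2$, so $|\la\rho_x|_\la+\|\la\rho_x\|_{L^\infty}\les\la$. Using also \eqref{mod}, \eqref{rho}, \eqref{boot} and \eqref{mep}, the right-hand side is $O(\la|J|+\la\|\ep\|_\la^2)+O(t^\infty)$. With \eqref{epJ} we obtain
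\[
|\dot J|\le\frac Kt|J|+C_Nt^N,
\]
where $K$ depends on neither $N$ nor $t_0$. Since $J(t_0)=0$, for $N\ge K$ we get
\[
|J(t)|\le C_N\int_{t_0}^t(t/t')^K\,t'^N\,dt'\le C_Nt^{N+1}.
\]
Thus $\|\ep\|_\la$, $m_1$ and $m_2$ are $O(t^\infty)$. Integrating $\dot\la/\beta(\la)=1+O(t^\infty)$ gives $\la-\ell=O(t^\infty)$, and then $\xi-X=O(t^\infty)$. For $T_0$ small this strictly improves \eqref{boot}, so these estimates hold on $[t_0,T_0]$. All derivatives of $W$ are bounded by powers of $1/\la$. Hence $z=u-U$ satisfies
\begin{equation}\label{zL2}
\|z(t)\|_{L^2}=O(t^\infty),\qquad t_0\le t\le T_0 .
\end{equation}

{\bf Step 3.} We pass to $H^k$ by a modified energy, a standard device (see e.g.\ \cite{Kw}).

We work on the maximal interval in $[t_0,T_k]$ on which $\|z\|_{H^k}\le1$. By \eqref{zL2} and interpolation, $\|z\|_{W^{k-1,\infty}}=O(t^\infty)$ there. Put $a=3u^2$, $g=\partial_x^{k-1}z$ and $f=g_x$. Since $k\ge3$, the norms $\|a\|_{H^3}$ and $\|a_t\|_{L^\infty}$ are bounded by a power of $1/t$. By \eqref{eqU} and the Leibniz rule,
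\[
g_t+Df=af+O(t^\infty),\qquad f_t+Df_x=af_x+(k+1)a_xf+O(t^\infty),
\]
with errors measured in $L^2$. Indeed each omitted product contains a derivative of $z$ of order at most $k-1$, and none of higher order. Hence
\begin{equation}\label{f2}
\frac d{dt}\int f^2=(2k+1)\int a_xf^2+O(t^\infty).
\end{equation}

The Fourier kernel of $[\Hl,b]$ vanishes at $(n,n')$ unless $|n|,|n'|\le|n-n'|$. So
\[
\|\partial_x^i[\Hl,b]\partial_x^jg\|_{L^2}\les\|b\|_{H^{i+j+1}}\|g\|_{L^2},
\]
and all the commutator terms below are $O(t^\infty)$. We have $Dg=\Hl f$ and $D(ag)=a\Hl f+\Hl(a_xg)+[\Hl,a]g_x$. Therefore
\[
\frac d{dt}\int ag\,Dg=\int(af-Df)\bigl(2a\Hl f+\Hl(a_xg)\bigr)+O(t^\infty).
\]
The terms $2\int a^2f\Hl f=-\int f[\Hl,a^2]g_x$ and $\int af\Hl(a_xg)$ are $O(t^\infty)$. The other two are
\begin{align*}
-2\int a\,Df\,\Hl f&=\int a_x(\Hl f)^2=\int a_xf^2-\int f[\Hl,a_x]\Hl g_x,\\
-\int Df\,\Hl(a_xg)&=-\int f_xa_xg=\int a_xf^2+\int a_{xx}fg .
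\end{align*}
Their sum is $2\int a_xf^2+O(t^\infty)$. With \eqref{f2} we find
\[
\frac d{dt}\Bigl(\int f^2-\frac{2k+1}2\int ag\,Dg\Bigr)=O(t^\infty).
\]
Since $z(t_0)=0$ and $\int ag\,Dg=O(t^\infty)$, it follows that $\|z\|_{H^k}=O(t^\infty)$. For $T_k$ small this improves the bound $\|z\|_{H^k}\le1$, and the proposition follows. \qed

\subsection{Proof of Theorem \ref{thm1}}
Let $T=T_3$ and $t_n\downarrow0$, and let $u_n$ be the solution with $u_n(t_n)=U(t_n)$. Fix $k\ge3$ and a small $t>0$. By Proposition \ref{prop:u}, for large $n$ the functions $u_n$ are bounded in $C([t,T];H^3)$, and $u_n(t)$ is bounded in $H^k$. The usual energy inequality $\frac d{dt}\|u\|_{H^k}^2\les\|u\|_{H^3}^2\|u\|_{H^k}^2$ then bounds $u_n$ in $C([t,T];H^k)$. The equation bounds the time derivatives.

A subsequence therefore converges in $C^\infty_{loc}((0,T]\times\T)$ to a solution $v$ with $\|v(t)-U(t)\|_{H^3}=O(t^\infty)$. Letting $t\to0$ in the conservation laws and using Proposition \ref{prop:W} and \eqref{massW}, we get $\int v=0$, $M(v)=M_Q$ and $E(v)=E_0$.

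The function $r=\la^{-1/2}(W-q)$ satisfies $\|r\|_{L^\infty}\les\la^{1/2}$ and $\|Dr\|_{L^1}\les1$. So $r\to0$ in $H^{1/2}\cap L^\infty$. Also $\int qDq\to M_Q$ by \eqref{per}. In view of \eqref{ellX}, the solution $u(t,x)=v(T-t,-x)$ has all the stated properties, with $\la(t)=\ell(T-t)$ and $x(t)=X(T-t)$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Write $M=M(u_0)$ and $E=E(u_0)$. Suppose that $\|D^{1/2}u(t_n)\|_{L^2}\to\infty$ along some sequence of times. For (a) we must show that $M=M_Q$, $\int u_0=0$ and $E\ge E_*$. We pass to subsequences freely.

{\bf Step 1.} The solution is close to a bubble.

Let $\la_n=M_Q\|D^{1/2}u(t_n)\|_{L^2}^{-2}$ and $W_n=\la_n^{1/2}u(t_n)$. At $\la=\la_n$,
\[
|W_n|_\la^2=M,\qquad\ip{\la DW_n,W_n}=M_Q,\qquad\ip{W_n^4,1}=2M_Q-4\la_nE .
\]
Take $\chi\in C_c^\infty(-\pi,\pi)$ with $0\le\chi\le1$ and $\int\chi^4\ge2\pi(1-\delta)$. By averaging, some translate of $W_n$ satisfies $\int\chi^4W_n^4\ge(1-\delta)\int_\T W_n^4$. By \eqref{gag},
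\[
\|D^{1/2}(\chi W_n)\|_{L^2(\R)}\le\|D^{1/2}W_n\|_{L^2(\T)}+C_\chi\|W_n\|_{L^2(\T)}=M_Q^{1/2}+C_\chi(M\la_n)^{1/2}.
\]
Let $\delta=\delta_n\to0$ slowly, and put $g_n(y)=(\chi_nW_n)(\la_ny)$. Then
\[
\int g_n^2\le M_Q,\qquad\int|D^{1/2}g_n|^2\le M_Q+o(1),\qquad\int g_n^4\ge2M_Q-o(1).
\]

We now use the standard compactness argument. Since the $L^4$ norms do not tend to zero, suitable translates of $g_n$ have a weak limit $g\ne0$. Set $\alpha_0=\int g^2$ and $\alpha_1=\int|D^{1/2}g|^2$. The Brezis-Lieb lemma and (Q2) give
\[
M_Q^2\le\alpha_0\alpha_1+(M_Q-\alpha_0)(M_Q-\alpha_1),
\]
which forces $\alpha_0=\alpha_1=M_Q$. So the convergence is strong and $g$ is an optimizer. After translating $\chi_n$ and $W_n$, and replacing $u$ by $-u$ if necessary, we have $g_n\to Q$.

The limit $h$ of $W_n$ given by Lemma \ref{lem:lim} satisfies $h\ge Q$, because $0\le\chi_n\le1$. It also satisfies $\int h^2\le M\le M_Q$. Hence $h=Q$ and $M=M_Q$. Consequently
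\[
\|W_n-q\|_\la^2=2M_Q-2\ip{W_n,[Q^3]}+\ip{q,[Q^3]}\to0 .
\]
After a small change of the parameters we obtain \eqref{dec}--\eqref{orth} at $t=t_n$, with $W=q$, $\la\to0$ and $\|\ep\|_\la\to0$.

{\bf Step 2.} Proof of (a).

We have $\int u_0=I\la^{1/2}+\la^{-1/2}\int_\T\ep$, and the last term is $O(|\ep|_\la)$. So $\int u_0=0$. It follows that $\ep=\ep_1-\la I/2\pi$, where $\ep_1$ has mean zero, and that
\[
\|\ep\|_\la^2=\|\ep_1\|_\la^2+2\la E_* .
\]
In particular $\la\les\|\ep\|_\la^2$. Since $M=M_Q$, \eqref{per} gives
\begin{equation}\label{epq}
|\ip{\ep,q}|\les\|\ep\|_\la^2 .
\end{equation}
Hence $|\ip{\ep_1,[g]}|\les\|\ep\|_\la^2$ for $g=Q,Q',\Lambda Q$. We expand $\la E+\frac12M$ around $q$ and use \eqref{per} and \eqref{coer}:
\begin{align*}
\la E=\tfrac12\ip{\cL\ep,\ep}+O(\|\ep\|_\la^3)&=\la E_*+\tfrac12\ip{\cL\ep_1,\ep_1}+O(\|\ep\|_\la^3)\\
&\ge\la E_*+\tfrac c2\|\ep_1\|_\la^2-C\|\ep\|_\la\bigl(\|\ep_1\|_\la^2+\la\bigr).
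\end{align*}
Letting $n\to\infty$ gives $E\ge E_*$, which proves (a). We also obtain $\|\ep\|_\la^2\les\la$.

{\bf Step 3.} Proof of (b).

By the local theory $\|D^{1/2}u(t)\|_{L^2}\to\infty$ as $t\uparrow T$, so Steps 1 and 2 apply to every sequence $t_n\uparrow T$. Up to a fixed sign, \eqref{dec}--\eqref{orth} therefore hold for all $t$ near $T$, with $C^1$ parameters, $(W,\beta)=(q,0)$, $\la\to0$ and $\|\ep\|^2_\la\les\la$. Here $\Psi\in\B^2$, so \eqref{mod} gives $|m_1|+|m_2|\les\la^{1/2}$.

Let $F_0:(0,2\pi)\to[0,1]$ be smooth, equal to $1$ on $(0,\delta)$ and to $0$ on $(2\delta,2\pi)$. Extend it periodically, and put $F=\phi\star F_0$ and $A=\ip{\ep,F}$. By the Cauchy-Schwarz inequality $|A|\les\delta^{1/2}$, and we fix $\delta$ so that $|A|\le I/4$. Lemma \ref{lem:star} gives
\[
\la F_x=[\phi]+O_{H^1}(\la),\qquad|\theta F|_\la\les1,\qquad\ip{\Theta q,F}=\tfrac I4+O(\la^{1/2}).
\]
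By \eqref{per} and (Q3), $\ip{q,[\phi]}\in S^2$ and $\cL[\phi]-\frac2Iq\in\B^3$. Using also \eqref{epq}, identity \eqref{test} becomes
\[
\la^2\dot A=-\tfrac12\la\dot\la\,(A+I/2)+O(\la).
\]
So $\la(A+I/2)^2$ has a bounded derivative, and hence $\la\les T-t$. Since $\la\|D^{1/2}u\|_{L^2}^2\to M_Q$, this is the claimed rate. Finally $\dot\xi=(1+o(1))/\la\gtrsim(T-t)^{-1}$, so $\xi(t)\to\infty$. \qed

\section{Proof of the estimates on the profile}\label{sec:W}

It remains to prove Proposition \ref{prop:W}. We look for corrections of the form $h=\tL^{-1}r$. We will see that $r$ then solves a transport equation, up to errors that gain a factor $\la^{1/2}$.

\subsection{Estimates on $\tL^{-1}$}

\begin{lemma}\label{lem:ell}
\textup{(a)} $\la D$ maps $\A^\gamma$ into $\A^\gamma\cap\B^{\gamma+1/2}$.

\textup{(b)} If $r\in\A^\gamma$, then $h=\tL^{-1}r$ satisfies $h\in\A^\gamma$ and $h-r\in\B^{\gamma+1/2}$.
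\end{lemma}

\begin{proof}
(a) We split the integral
\[
\la Df(x)=\frac1{2\pi}\int_\R\frac{2f(x)-f(x+\la y)-f(x-\la y)}{y^2}\,dy
\]
at $|y|=1$. With \eqref{shift} this gives
\[
\|\la Df\|_{L^1}\les\la^2\|f_{xx}\|_{L^1}+\min\bigl(\|f\|_{L^1},\ \la^{1/2}\|f\|_{W^{1,1}}\bigr).
\]
The claim follows, since $\la D$ commutes with $\partial_x$ and $\theta\la D=\la D(\theta+1)$.

(b) The operator $R=(1+\la D)^{-1}=\int_0^\infty e^{-\sigma}e^{-\sigma\la D}d\sigma$ is an average of Poisson convolutions, so it is a contraction on $L^1$. It commutes with $\partial_x$, and $[\theta,R]=R^2-R$. Hence it preserves $\A^\gamma$ and $\B^\gamma$. Write
\[
\tL=R^{-1}-P,\qquad Ph=3q^2h-\ip{h,[Q']}[Q'] .
\]
Then $P\A^\gamma\subset\B^{\gamma+1}$, and $h=Rr+h_1$ with $\tL h_1=PRr\in\B^{\gamma+1}$.

By ellipticity $h_1$ is smooth in $(\la,x)$. Every iterated commutator of $\tL$ with $\theta$ and $\la\partial_x$ is a multiple of $\la D$ plus an operator bounded on $L^2$ uniformly in $\la$. So \eqref{inv} and induction on $j+k$ give $|\theta^k(\la\partial_x)^jh_1|_\la\les\la^\gamma$. By the Cauchy-Schwarz inequality, $Ph_1\in\B^{\gamma+1}$. Therefore $h_1=R(PRr+Ph_1)\in\B^{\gamma+1}$, and $h\in\A^\gamma$. Finally $h-r=Ph-\la Dh\in\B^{\gamma+1/2}$ by (a).
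\end{proof}

\subsection{Estimates on the wake}
Set
\[
\cT=2\mu\Theta+\partial_x,\qquad\kappa=\mu\coth\pi\mu,\qquad\tau p(\la)=e^{2\pi\mu}p(e^{-4\pi\mu}\la).
\]
Thus $E_0=I^2\kappa/4$. The operator $\tau$ represents the delay of one turn. It commutes with $\theta$ and multiplies each seminorm of $S^\gamma$ by at most $e^{2\pi\mu(1-2\gamma)}$. So $1-\tau$ is invertible on $S^\gamma$ for $\gamma>1/2$.

For $p\in S^\gamma$, let $j_p$ be the periodic function equal to $e^{\mu x}p(e^{-2\mu x}\la)$ for $0<x<2\pi$. Its limits at $0^+$ and $0^-$ are $p$ and $\tau p$. Moreover $\theta j_p=j_{\theta p}$ and $\cT j_p=(p-\tau p)\delta_0$. We smooth its jump by setting $r_p=\phi\star j_p$.

\begin{lemma}\label{lem:wake}
Let $p\in S^\gamma$. Then $r_p\in\A^\gamma$, and
\begin{gather*}
\cT r_p-\la^{-1}(p-\tau p)[\phi]\in\B^{\gamma+1/2},\qquad\ip{r_p,[\phi]}-\tfrac12(p+\tau p)\in S^{\gamma+1/2},\\
\theta r_p-r_{\theta p}\in\B^{\gamma+1/2},\qquad|\theta r_p-r_{\theta p}|_\la\les\la^\gamma .
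\end{gather*}
\end{lemma}

\begin{proof}
We have $\|j_p\|_{W^{1,\infty}(0,2\pi)}\les\la^\gamma$. By Lemma \ref{lem:star}(a), derivatives of $g\star j_p$ are sums of terms of the same form, in which $p$ is replaced by $\theta p$, or $g$ by $g'$ or $(yg)'$. The last two functions have integral zero. So Lemma \ref{lem:star}(b) gives $g\star j_p\in\A^\gamma$. If $\int g=0$, it also gives $g\star j_p\in\B^{\gamma+1/2}$ and $|g\star j_p|_\la\les\la^\gamma$. We apply this to
\[
\theta r_p-r_{\theta p}=-(y\phi)'\star j_p,\qquad\cT r_p=\la^{-1}(p-\tau p)[\phi]-2\mu(y\phi)'\star j_p .
\]

For even $g$ let $\Delta(g,p)=g\star j_p(0)-\frac12(p+\tau p)\int g$. By Lemma \ref{lem:star}, $|\Delta(g,p)|\les\la^{\gamma+1/2}$ and $\theta\Delta(g,p)=\Delta(g,\theta p)-\Delta((yg)',p)$. Hence $\Delta(g,p)\in S^{\gamma+1/2}$. The choice $g=\phi*\phi$ gives the remaining claim.
\end{proof}

The leading wake is $w=r_{p_0}\in\A^1$, where $p_0=-\mu I\la/(1-e^{-2\pi\mu})$. Since $\theta p_0=p_0$ and $\tau p_0=e^{-2\pi\mu}p_0$, the lemma gives
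\begin{gather}
\cT w+\mu I[\phi]\in\B^{3/2},\qquad\ip{w,[\phi]}+\tfrac12I\kappa\la\in S^{3/2},\label{w1}\\
\Theta w-\tfrac12w\in\B^{3/2},\qquad|\Theta w-\tfrac12w|_\la\les\la .\label{w2}
\end{gather}
The higher corrections are governed by the following delay equation.

\begin{lemma}\label{lem:delay}
Let $\gamma>1$ and $g\in S^\gamma$. There is $z\in S^\gamma$ such that
\[
2\mu(1+\tau)\Theta z-\kappa(1-\tau)z=g .
\]
\end{lemma}

\begin{proof}
Put $\la=e^{2\mu\sigma}$, $z=\la^{1/2}\zeta(\sigma)$ and $g=\la^{1/2}G(\sigma)$. The equation becomes
\begin{equation}\label{delay}
\zeta'(\sigma)+\zeta'(\sigma-2\pi)-\kappa\bigl(\zeta(\sigma)-\zeta(\sigma-2\pi)\bigr)=G(\sigma).
\end{equation}
The class $S^\gamma$ corresponds to functions whose derivatives of all orders are $O(e^{k_0\sigma})$, where $k_0=\mu(2\gamma-1)>\mu$. The characteristic function of \eqref{delay} is
\[
d(k)=k(1+e^{-2\pi k})-\kappa(1-e^{-2\pi k})=(1-e^{-2\pi k})(k\coth\pi k-\kappa).
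\]
Recall that $\pi k\coth\pi k=1+2\sum_{n\ge1}k^2/(k^2+n^2)$. This function is strictly increasing for $k>0$, and its imaginary part has the sign of $\operatorname{Im}k^2$. So $k=\mu$ is the only zero of $d$ with $\operatorname{Re}k>0$.

Fix $k_1\in(\mu,k_0)$. For $\operatorname{Re}k\ge k_1$ we have $|1+e^{-2\pi k}|\ge1-e^{-2\pi\mu}$, and hence $|d(k)|\gtrsim|k|$. By the Paley-Wiener theorem, $1/d$ is the Laplace transform of a function $\eta$ supported in $[0,\infty)$ with $e^{-k_1\sigma}\eta\in L^2$. Thus $\eta$ is a fundamental solution of \eqref{delay}, and $e^{-k_0\sigma}\eta\in L^1$. The function $\zeta(\sigma)=\int_0^\infty\eta(\sigma')G(\sigma-\sigma')d\sigma'$ solves \eqref{delay} and satisfies the required bounds.
\end{proof}

\begin{lemma}\label{lem:transp}
Let $\gamma>1$, $f\in\B^\gamma$ and $g\in S^\gamma$. There are $r\in\A^\gamma$ and $b\in S^{\gamma-1}$ such that
\[
\cT r+\tfrac b2\bigl(I[\phi]+w\bigr)-f\in\B^{\gamma+1/2},\qquad\ip{r,[\phi]}-g\in S^{\gamma+1/2}.
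\]
\end{lemma}

\begin{proof}
Let $\tilde r(\la,x)=\int_0^\infty e^{\mu\sigma}f(e^{-2\mu\sigma}\la,x-\sigma)\,d\sigma$. Since $\gamma>1/2$, the integral and its $\theta$-derivatives converge in $L^1$, with $\|\theta^k\tilde r\|_{L^1}\les\la^\gamma$. Moreover $\cT\tilde r=f$. By induction on the number of $x$-derivatives, the relation $\partial_x\tilde r=f-2\mu\Theta\tilde r$ shows that $\tilde r$ is smooth and belongs to $\A^\gamma$. As $\ip{\tilde r,[\phi]}\in S^\gamma$, we are reduced to the case $f=0$.

For $z\in S^\gamma$ to be chosen, put
\[
p=2\mu I(1-\tau)^{-1}\Theta z,\qquad r=r_p+\la^{-1}zw,\qquad b=-4\mu\,\theta(\la^{-1}z).
\]
Then $\cT(\la^{-1}zw)=-\frac b2w+\la^{-1}z\,\cT w$. By Lemma \ref{lem:wake} and \eqref{w1} we have, modulo $\B^{\gamma+1/2}$,
\[
\cT r+\tfrac b2\bigl(I[\phi]+w\bigr)\equiv\la^{-1}\bigl((1-\tau)p-\mu Iz-2\mu I(\theta z-z)\bigr)[\phi]=0 .
\]
Similarly, modulo $S^{\gamma+1/2}$,
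\[
\ip{r,[\phi]}\equiv\tfrac12(1+\tau)p-\tfrac12I\kappa z=\tfrac I2(1-\tau)^{-1}\bigl(2\mu(1+\tau)\Theta z-\kappa(1-\tau)z\bigr).
\]
It remains to choose $z$ by Lemma \ref{lem:delay}, with right-hand side $\frac2I(1-\tau)g$.
\end{proof}

\subsection{The iteration}
If $W\in q+\A^1$, then $W^3-q^3\in\B^2$. Also $\la D(W-q)\in\B^{3/2}$ by Lemma \ref{lem:ell}(a). So \eqref{per} gives
\begin{equation}\label{grad}
\rho(W)-W=\la DW-W^3\in-q+\B^{3/2}.
\end{equation}

\begin{lemma}\label{lem:exp}
Let $W\in q+\A^1$ and $\beta\in2\mu+S^{1/2}$. Let $\gamma\ge1$, $r\in\A^\gamma$ and $h=\tL^{-1}r$. Then
\begin{align}
\rho(W+h)-\rho(W)-r&\in S^\gamma[Q']+\A^{\gamma+1},\label{x1}\\
\Psi(W+h,\beta)-\Psi(W,\beta)-\cT r&\in S^{\gamma-1}[Q'']+\B^{\gamma+1/2},\label{x2}\\
e(W+h)-e(W)+\tfrac I2\ip{r,[\phi]}&\in S^{\gamma+1/2}.\label{x3}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ell}, $h\in\A^\gamma$. The left-hand side of \eqref{x1} equals
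\[
-\ip{h,[Q']}[Q']-3(W^2-q^2)h-3Wh^2-h^3,
\]
which proves \eqref{x1}. We get \eqref{x2} by differentiating in $x$, since $\beta\Theta h-2\mu\Theta r\in\B^{\gamma+1/2}$.

Next, apply \eqref{grad} to $W_\sigma=W+\sigma h$:
\[
e(W+h)-e(W)=\int_0^1\ip{\la DW_\sigma-W_\sigma^3,h}\,d\sigma\in-\ip{q,h}+S^{\gamma+1/2}.
\]
By parity, \eqref{per} and (Q3), $\tL[\Lambda Q]=\cL[\Lambda Q]\in-q+\B^3$. Hence $-\ip{q,h}\in\ip{[\Lambda Q],r}+S^{\gamma+2}$. Since $\Lambda Q=-\frac I2\phi$, this gives \eqref{x3}.
\end{proof}

We say that $(W,\beta)\in(q+\A^1)\times(2\mu+S^{1/2})$ is a \emph{profile of order $\gamma$} if
\[
\Psi(W,\beta)\in\B^\gamma,\qquad e(W)-\la E_0\in S^\gamma .
\]
The multiple of $[Q'']$ in \eqref{x2} comes from the kernel of $L$. The energy condition removes it.

\begin{lemma}\label{lem:nu}
Let $W\in q+\A^1$ and $\beta\in2\mu+S^{1/2}$. Assume that $e(W)-\la E_0\in S^{\gamma+1/2}$, and that $\Psi(W,\beta)=\nu[Q'']+f$ with $\nu\in S^{\gamma-1}$ and $f\in\B^{\gamma+1/2}$. Then $(W,\beta)$ is a profile of order $\gamma+1/2$.
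\end{lemma}

\begin{proof}
Since $(\theta-1)\la=0$, the last identity in \eqref{cons} gives $\ip{\Psi,\rho-W}\in S^{\gamma+1/2}$. By \eqref{grad} and \eqref{per},
\[
\ip{f,\rho-W}\in S^{\gamma-1/2},\qquad\ip{[Q''],\rho-W}\in\int Q'^2+S^{1/2}.
\]
Hence $\nu\in S^{\gamma-1/2}$, and so $\nu[Q'']\in\B^{\gamma+1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}]
{\bf Step 1.} The first profile.

By \eqref{per}, $\Psi(q,2\mu)\in\mu I[\phi]+\B^2$ and $e(q)\in S^2$. Let $W_0=q+\tL^{-1}w$ and $\beta_0=2\mu$. Lemma \ref{lem:exp} with $\gamma=1$ and \eqref{w1} give
\[
\Psi(W_0,\beta_0)\in S^0[Q'']+\B^{3/2},\qquad e(W_0)\in\tfrac14I^2\kappa\la+S^{3/2}=\la E_0+S^{3/2}.
\]
By Lemma \ref{lem:nu}, $(W_0,\beta_0)$ is a profile of order $3/2$.

{\bf Step 2.} Induction.

Let $(W,\beta)$ be a profile of order $\gamma\ge3/2$ with $W\in W_0+\A^{3/2}$. Apply Lemma \ref{lem:transp} with $f=-\Psi(W,\beta)$ and $g=\frac2I(e(W)-\la E_0)$, and set $h=\tL^{-1}r\in\A^\gamma$. By Lemma \ref{lem:ell}(b), $W+h\in q+w+\B^{3/2}$. So \eqref{w2} gives
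\[
\Psi(W+h,\beta+b)-\Psi(W+h,\beta)=b\,\Theta(W+h)\in\tfrac b2\bigl(I[\phi]+w\bigr)+\B^{\gamma+1/2}.
\]
Together with \eqref{x2} and \eqref{x3}, this yields
\[
\Psi(W+h,\beta+b)\in S^{\gamma-1}[Q'']+\B^{\gamma+1/2},\qquad e(W+h)-\la E_0\in S^{\gamma+1/2}.
\]
By Lemma \ref{lem:nu}, $(W+h,\beta+b)$ is a profile of order $\gamma+1/2$. We obtain in this way profiles $(W_n,\beta_n)$ of order $(n+3)/2$, whose increments satisfy
\[
h_n=W_n-W_{n-1}\in\A^{(n+2)/2},\qquad b_n=\beta_n-\beta_{n-1}\in S^{n/2}.
\]

{\bf Step 3.} Summation.

Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and set
\[
W=W_0+\sum_{n\ge1}\chi(\la/\delta_n)h_n,\qquad\beta=\beta_0+\sum_{n\ge1}\chi(\la/\delta_n)b_n .
\]
We choose $\delta_n\downarrow0$ so fast that the first $n$ seminorms of the $n$-th terms, in $\A^{(n+1)/2}$ and $S^{(n-1)/2}$ respectively, are at most $2^{-n}$. Then $W-W_n\in\A^{(n+3)/2}$ and $\beta-\beta_n\in S^{(n+1)/2}$ for all $n\ge0$. By Lemma \ref{lem:ell}(a) and \eqref{grad}, changing a profile by an element of $\A^\gamma\times S^{\gamma-1}$ changes $(\rho,\Psi,e)$ by an element of $\A^\gamma\times\B^\gamma\times S^\gamma$. So $(W,\beta)$ is a profile of every order.

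Lemma \ref{lem:ell}(a) gives $\la D(W-q)\in\B^{3/2}$. Finally, \eqref{per} and \eqref{x1} give
\[
\rho(W)\in\rho(W_0)+\A^{3/2}\subset w+\B^2+\A^{3/2}\subset\A^1 .
\]
The class $\B^2+\A^{3/2}$ is stable under $\Theta$, and its elements satisfy $|f|_\la\les\la$. Thus \eqref{rho} follows from \eqref{w2}.
\end{proof}

\end{document}
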